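# Random graph matching below Otter's threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let two Erdős–Rényi graphs have average degree $\lambda$ and edge correlation $\rho$ below Otter's threshold. We identify an explicit quantity $K_*=K_*(n,\lambda,\rho)$ with two properties. The hidden matching can be recovered in time $n^{O(1)}\exp(K_*^{1+\varepsilon})$, and polynomials of degree $K_*^{1-\varepsilon}$ cannot strongly separate correlated from independent graphs. This tradeoff extends from Otter's threshold to within polylogarithmic factors of the information-theoretic threshold. It yields polynomial-time matching below Otter's threshold at subpolynomial degrees, and at vanishing correlation for polynomial degrees.

## 1. Introduction

Let $\pi$ be a uniform permutation of $[n]$. Under $\mathbb P$, the pairs $(A_{ij},B_{\pi(i)\pi(j)})$, $i<j$, are independent, and each consists of two Bernoulli$(q)$ variables with correlation $\rho>0$. Under $\mathbb Q$, the graphs $A$ and $B$ are independent copies of $G(n,q)$. Throughout, $q\le 1/2$ and $\lambda=nq$. *Matching* means recovering $\pi$, and *detection* means testing $\mathbb P$ against $\mathbb Q$.

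Let $T(x)=\sum_t x^{|V(t)|}$, summed over unlabelled rooted trees. Its radius of convergence is Otter's constant $\alpha\approx0.338$, and $T(\alpha)=1$ [14].

### Previous results

- **Information.** Exact matching is possible when $n\rho\min\{q,\rho\}\ge C\log n$ [19].
- **Polynomial time.** Mao, Wu, Xu and Yu [12] match when $\rho^2>\alpha$. See [8] for constant degree and [5] for a recent faster algorithm. Ding and Li [7] handle every constant $\rho>0$ when $\lambda\ge n^{\Omega(1)}$.
- **Slower algorithms.** Barak, Chou, Lei, Schramm and Sheng [2] use time $n^{O(\log n)}$ for $\rho\ge(\log n)^{-o(1)}$, in ranges of degrees starting at $n^{\Omega(1/\log\log n)}$. Mossel and Xu [13] use time $\exp(n^{O(\varepsilon)})$ for constant $\rho$ and $\lambda\le n^\varepsilon$.
- **Lower bounds.** Ding, Du and Li [6] rule out detection by polynomials of degree $O(1/\rho)$. For $\rho^2\le\alpha-\varepsilon$ and $\lambda=n^{o(1)}$, they rule out degree $\exp(o(\min\{\log n/\log\lambda,\sqrt{\log n}\}))$. For constant $\lambda$, Chen, Ding, Gong and Li [4] reach degree $n^{o(1)}$ in a conditioned model. Li [10] derives conditional hardness of partial matching.

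These results suggested that the polynomial-time threshold is $\sqrt\alpha$ whenever $\lambda=n^{o(1)}$, and that correlation bounded away from zero is needed at polynomial degrees. We show that both suggestions are false, and replace them by one formula.

### New results

For $\rho^2<\alpha$, define
$$
\tau=T(\rho^2),\qquad \delta=\min\Big\{1,\frac{\log(\lambda/\rho)}{\log n}\Big\},\qquad K_*=\tau^{-1/\delta}.
$$
Note that $\rho^2\le\tau\le\rho^2/\alpha$.

**Theorem 1 (algorithm).** Fix $\varepsilon>0$ and $\rho_0\in[0,\sqrt\alpha)$. There is a constant $C$ such that, if
$$
\rho\to\rho_0,\qquad q\le n^{-\varepsilon},\qquad n\rho\min\{q,\rho\}\ge(\log n)^C,
$$
then a randomized algorithm running in time $n^C\exp(K_*^{1+\varepsilon})$ recovers $\pi$ exactly with probability $1-o(1)$. It also solves detection with error $o(1)$.

**Theorem 2 (low-degree bound).** Fix $\varepsilon>0$. Suppose $\rho^2\le\alpha-\varepsilon$ and $\lambda\rho\ge1$, and put $\bar\delta=\min\{1,\log(154\lambda/\rho)/\log n\}$. Every polynomial $f(A,B)$ of degree $D\le\tau^{-(1-\varepsilon)/\bar\delta}$ satisfies
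$$
|\mathbb E_{\mathbb P}f-\mathbb E_{\mathbb Q}f|\le C(\varepsilon)\Big(\sqrt{\operatorname{Var}_{\mathbb P}f}+\sqrt{\operatorname{Var}_{\mathbb Q}f}\Big).
$$
In particular, $f$ does not strongly separate $\mathbb P$ and $\mathbb Q$.

When $\lambda/\rho\to\infty$, Theorem 2 rules out degree $K_*^{1-\varepsilon}$ for every fixed $\varepsilon$. For constant $\lambda$, it rules out degree $n^{c}$ for some $c>0$.

Here are four special cases, with $0<a<1$.

| Regime | $K_*$ | Time for exact matching |
|---|---|---|
| $\lambda=n^{c/\log\log n}$, $\rho$ fixed | $(\log n)^{\log(1/\tau)/c+o(1)}$ | polynomial if $T(\rho^2)>\mathrm e^{-c}$ |
| $\lambda=n^a$, $\rho=(\log n)^{-b}$ | $(\log n)^{2b/a+o(1)}$ | polynomial if $b<a/2$ |
| $(\log n)^C\le\lambda\le n^{o(1/\log\log n)}$, $\rho$ fixed | $n^{(1+o(1))\log(1/\tau)/\log\lambda}$ | $\exp(K_*^{1+\varepsilon})$ |
| $\lambda=n^a$, $\rho=n^{-b}$, $0<b<\min\{a,\frac12\}$ | $n^{2b/\min\{1,a+b\}+o(1)}$ | $\exp(K_*^{1+\varepsilon})$ |

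In the first two rows, the reverse strict inequality makes polynomials of degree $(\log n)^{1+\Omega(1)}$ fail.

The two theorems match under the usual heuristic that degree $D$ corresponds to time $n^{O(1)}\exp(D^{1+o(1)})$; see [18]. Theorem 2 is not a lower bound against all algorithms. Theorem 1 does not cover constant degree or $q=n^{-o(1)}$.

A *seed* is a vertex whose image under $\pi$ is revealed. Seed sets are chosen independently of the graphs. The main step towards Theorem 1 is the following.

**Theorem 3 (seeded matching).** Fix $\varepsilon,\zeta\in(0,1)$ and $\rho_0\in[0,\sqrt\alpha)$. There is a constant $C_*$ such that, if
$$
\rho\to\rho_0,\quad \lambda\ge(\log n)^{C_*},\quad \delta\le1-\zeta,\quad \log(\lambda\rho)\ge\zeta\log(\lambda/\rho),
$$
then $K=\lceil K_*^{1+\varepsilon}+C_*\log n/\log\log n\rceil$ seeds suffice to recover $\pi$ in polynomial time with probability $1-o(1)$.

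### Ideas and credits

Guessing $K$ seeds costs $n^K$. We reduce this to $n^{O(1)}K^{O(K)}$ by listing the copies of a long, thin graph that only just appears in the intersection of $A$ and $B$.

Given seeds, we look for a common rooted subgraph with seeds at its leaves. It has about $1/\delta$ edges per leaf. Each leaf gains a factor $K$ in signal and each edge loses a factor $\rho^2$. Testing local neighbourhoods improves $\rho^2$ to $\tau$, which explains the condition $K\tau^{1/\delta}>1$.

The construction draws on rare common subgraphs [2], rooted graphs with many branches [12], labelled leaves [9, 17], balanced graphs and caterpillars [3, 15], and the Gaussian limit of correlated trees [8].

The lower bound uses the Fourier calculation of [11] and the exclusion of dense subgraphs from [6]. We replace conditioning by an explicit signed reweighting, a certificate in the spirit of [16].

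### Conventions

Algorithms know $n,q,\rho$. Put $s=q+\rho(1-q)$ and $p=qs$. In analysing algorithms we relabel $B$ so that $\pi$ is the identity. Then $A\cap B\sim G(n,p)$. "With high probability" is abbreviated w.h.p.

Let $p_{ab}$ denote the law of one aligned pair of edge indicators. By [19, Theorem 4], if $n(\sqrt{p_{00}p_{11}}-\sqrt{p_{01}p_{10}})^2\ge 2\log n$, then w.h.p. $\pi$ is the unique permutation maximizing the number of common edges. The left side is at least $n\rho\min\{q,\rho\}/32$. Hence, in Theorems 1 and 3, **it suffices to compute a list of permutations containing $\pi$.**

## 2. Proof of Theorem 2

Assume $D\ge1$. Put $x=\log(1/\tau)$, which is bounded below in terms of $\varepsilon$. Put $\ell=\log(154\lambda\rho)$ and
$$
w=\min\{1,\ell/\log(n/D)\},
$$
with $w=1$ if $D\ge n$. Then
$$
w\log D\le(1-\varepsilon)x. \tag{1}
$$
This is immediate if $\bar\delta=1$. Otherwise $\bar\delta\log n\ge\ell+x$, so $\log D\le(1-\varepsilon)x\log n/(\ell+x)$ and $\log(n/D)\ge\ell\log n/(\ell+x)$, which give (1).

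Call an edge set $S$ *dense* if $(1-w)|S|>v(S)$, where $v(S)$ counts its endpoints. Call it *admissible* if it has no dense subset.

### Counting admissible graphs

Let $\Xi=\sum_H\rho^{2|E(H)|}$, summed over unlabelled admissible graphs with at most $D$ edges and no isolated vertices. We claim that $\Xi\le C(\varepsilon)$.

A graph is a multiset of components, so $\Xi\le\exp(\Xi_c/(1-\alpha))$, where $\Xi_c$ is the sum over connected graphs. Trees contribute at most $\tau/\rho^2\le1/\alpha$. Any other connected graph is a 2-core with a rooted tree attached at each vertex. The graphs with a given core having $j$ edges and $v\le j$ vertices contribute at most $\rho^{2j}(\tau/\rho^2)^v\le\tau^j$.

To count cores, put $k=j-v\le wj$. Start at any vertex and number vertices as they are discovered. Repeatedly take the lowest-numbered vertex with an unexplored edge, and walk along unexplored edges until reaching a vertex already discovered. There are $k+1$ walks. Their nondecreasing starting points, their lengths and their endpoints determine the core. So there are at most
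$$
\binom j{k+1}\binom{j-1}{k}v^{k+1}\le j^2(8D/w^2)^{wj}
$$
cores. By (1),
$$
\Xi_c\le\frac1\alpha+\sum_{j\le D}j^3\big[(8/w^2)^w\mathrm e^{-\varepsilon x}\big]^j.
$$
If $(8/w^2)^w\le \mathrm e^{\varepsilon x/2}$, this is bounded. Otherwise $x$ and $1/w$ are bounded in terms of $\varepsilon$, so $D$ is bounded by (1). The claim follows in both cases.

### Removing dense graphs

Let $\chi(z)=(z-q)/\sqrt{q(1-q)}$, and let $\chi_S(A)=\prod_{e\in S}\chi(A_e)$. Condition on $\pi$, and set
$$
Y_e=\chi(A_e)\chi(B_{\pi e}),\qquad h_e=\frac{Y_e}{1+\rho Y_e}.
$$
The density of an aligned pair with respect to an independent pair is $1+\rho Y_e$. Therefore, for $i,j\in\{0,1\}$,
$$
\mathbb E_{\mathbb P}\big[h_e\,\chi(A_e)^i\chi(B_{\pi e})^j\big]=\mathbf 1\{i=j=1\}. \tag{2}
$$
Summing over the four states gives
$$
\rho^2\mathbb E_{\mathbb P}h_e^2\le\rho q+\frac{2\rho^2q}{1-\rho}+\rho^2q^2\le5\rho q.
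$$

Let $a(S)$ be the indicator of admissibility, and let $\hat a(R)=\sum_{S\subseteq R}(-1)^{|R\setminus S|}a(S)$ be its Möbius transform. Define
$$
g=\sum_{|R|\le D}\hat a(R)\rho^{|R|}\prod_{e\in R}h_e .
$$
By (2) and Möbius inversion, for $|S|\le D$,
$$
\mathbb E_{\mathbb P}\big[g\,\chi_S(A)\chi_{S'}(B)\mid\pi\big]=a(S)\rho^{|S|}\mathbf 1\{S'=\pi S\}.
$$
Average over $\pi$, square, and sum over $|S|+|S'|\le D$. Each admissible isomorphism class $H$ contributes at most $\rho^{2|E(H)|}$. Also $\mathbb E_{\mathbb P}g=1$. The products $\chi_S(A)\chi_{S'}(B)$ are orthonormal under $\mathbb Q$, so Cauchy–Schwarz gives
$$
|\mathbb E_{\mathbb P}[gf]-\mathbb E_{\mathbb Q}f|\le\sqrt{\Xi\operatorname{Var}_{\mathbb Q}f},\qquad
|\mathbb E_{\mathbb P}[gf]-\mathbb E_{\mathbb P}f|\le\sqrt{\operatorname{Var}_{\mathbb P}g\,\operatorname{Var}_{\mathbb P}f}.
$$
It remains to show that $\operatorname{Var}_{\mathbb P}g\le2$. If $w=1$ then $g=1$, so assume $w<1$.

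If some edge of $R$ lies in no minimal dense subset of $R$, toggling that edge shows that $\hat a(R)=0$. Moreover, a nonempty union of minimal dense sets is dense. Indeed, $(1-w)|S|-v(S)$ is supermodular, and it is nonpositive on proper subsets of a minimal dense set. Since the products of the $h_e$ are orthogonal and $|\hat a(R)|\le2^{|R|}$,
$$
\operatorname{Var}_{\mathbb P}g\le\sum_{R\text{ dense},\,|R|\le D}(20\rho q)^{|R|}
\le\sum_{v\le D}\Big(\frac{\mathrm en}v\Big)^v\sum_{j>v/(1-w)}(28\rho qv)^j .
$$
Now $154\lambda\rho=(n/D)^w$, so $28\rho qv\le\frac12(D/n)^{1-w}$. The term indexed by $v$ is therefore at most $2[77\lambda\rho(D/n)^w]^v=2^{1-v}$. These terms sum to at most 2. ∎

## 3. Finding seeds

**Proposition 4.** Suppose $q\le n^{-\varepsilon}$, $K\to\infty$, $K\le(\log n)^{O(1)}$ and $np\ge K^3$. Suppose a polynomial-time algorithm recovers $\pi$ w.h.p. from $K$ seeds. Then, without seeds, one can compute in time $n^{O(1)}(K/s)^{O(K)}$ a list that contains $\pi$ w.h.p.

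*Proof.* Define $\kappa\in[1,1/\varepsilon]$ by $np^\kappa=K^3$. Let $\Gamma$ be the graph on $[K]$ in which $t$ is joined to the $\min\{t-1,\lfloor\kappa t\rfloor-\lfloor\kappa(t-1)\rfloor\}$ vertices immediately before it. Its first $t$ vertices span $\kappa t-O(1)$ edges.

Every set $U$ spans at most $\kappa|U|$ edges. To see this, take a maximal interval $I$ of $U$. If $1\in I$, it sends at most $\kappa|I|$ edges backwards. Otherwise it sends at most $\kappa|I|+1$, and one of them leaves $U$.

The algorithm lists all embeddings $\varphi$ of $\Gamma$ in $A$ and $\psi$ of $\Gamma$ in $B$, extending one vertex at a time. At stage $t$, the expected list size is at most $n^tq^{\kappa t-O(1)}=n^{O(1)}(K^3s^{-\kappa})^t$. By Markov's inequality, we may impose the stated time bound. For each pair $(\varphi,\psi)$, the algorithm deletes the edges of the two copies and runs the seeded algorithm with seeds $\varphi(t)\mapsto\psi(t)$.

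Let $Y$ count embeddings of $\Gamma$ in $A\cap B$. Grouping pairs of embeddings by their number $v$ of shared vertices gives
$$
\frac{\mathbb EY^2}{(\mathbb EY)^2}\le\sum_{v=0}^K\frac{K^{2v}}{(n)_v\,p^{\kappa v}}=1+O(1/K),
$$
where $(n)_v$ is the falling factorial.

Consider the planted law: choose a uniform injection $\varphi$, then condition on $\varphi(\Gamma)\subseteq A\cap B$. Its marginal on $(A,B)$ has density $Y/\mathbb EY$, so it is within total variation $o(1)$ of the original law. It therefore suffices to succeed under the planted law.

Under that law, deleting $\varphi(\Gamma)$ leaves the original model conditioned on $O(K)$ specified pairs being absent from both graphs. This conditioning has probability $1-O(Kq)=1-o(1)$. So the run with $(\varphi,\varphi)$ succeeds w.h.p. ∎

## 4. Templates

A *template* is a graph with a root and some degree-one vertices called *terminals*. Its other vertices are *internal*. A *$\theta$-sharing* splits each edge into two nonnegative shares with sum 1, one for each endpoint. Terminals must receive 0, and each internal vertex must receive $1+\theta$ in total.

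Fix $\Theta\ge1$ and an integer $L$ that is large in terms of $\Theta$. Write $\{\cdot\}$ for the fractional part. Let
$$
0<\theta\le\Theta,\qquad 0<g\le\min(\{\theta\},\theta/L^3),\qquad g'=\frac{g}{20(\Theta+2)^2}.
$$
Constants in this section depend only on $\Theta$ and $L$.

A *piece* has a top vertex with one edge dangling upwards. If it has $m$ internal vertices and $e$ edges, including the dangling one, its *excess* is $a=e-(1+\theta)m$. In a $\theta$-sharing, this is the share passed up the dangling edge. A lone terminal has $(m,a)=(0,1)$. *Joining* $r$ copies of a piece below a new internal top vertex changes $(m,a)$ to $(rm+1,ra-\theta)$.

### 4.1 The base

We first build a piece called the *base*, with parameters $(m_1,a_1)$.

**Tree case: $\theta\le1/20$.** Start from a terminal. Join one copy if the current excess exceeds $1/3$, and two copies otherwise. Stop as soon as there are more than $L$ terminals.

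All excesses exceed $0.28$, and from the first doubling onwards they are below $2/3$. The base has at most $2L$ terminals, and $L\le\theta m_1\le2L$.

**Cycle case: $\theta>1/20$.** Put $M=20L$. Call $\theta$ *exceptional* if $\{\theta\}<1/(4M)$. In that case $\theta>1$, and we take $m_1=M$ and $a_1=1-M\{\theta\}$. Otherwise choose $m_1\in[M,3M]$ such that
$$
a_1:=\{-m_1\theta\}\in[\max(0,1/2-\theta),\,3/4].
$$
For $\theta\le1/2$, this is possible because the target interval is longer than the step $\theta$. For $\theta>1/2$, failure would force $\theta$ to be within $1/(8M)$ of an integer. Since $\theta$ is not exceptional, it would lie below that integer. Then $\{-M\theta\}<1/8$, a contradiction.

Choose $z\in[1/2,1)$ so that every $y_t=\{z-t\theta\}$, $0\le t<m_1$, is at distance at least $1/(20M)$ from the integers. The excluded values of $z$ have measure at most $0.3$.

Take a cycle $x_0,x_1,\dots,x_{m_1}=x_0$ with top $x_0$. The edge $x_tx_{t+1}$ gives share $y_t$ to $x_{t+1}$ and $1-y_t$ to $x_t$. Attach $\theta+y_t-y_{t-1}$ terminals to $x_t$ for $0<t<m_1$. Attach $\theta+a_1+z-1-y_{m_1-1}$ terminals to $x_0$. These numbers are integers greater than $-1$, so they are nonnegative. Every cycle vertex receives $1+\theta$, and the excess is $a_1$.

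In both cases,
$$
L\le\theta m_1\le60\Theta L,\qquad gm_1\le1/(800L),
$$
and the base has $O(1)$ terminals.

### 4.2 The upper levels

The base is the level-1 piece. If the level-$t$ piece has $a_t>gm_t$, join $r_{t+1}=\lceil\theta/a_t\rceil$ copies to form level $t+1$. Otherwise stop, and call this last level $\ell$.

We have $0\le a_{t+1}<a_t$, so the process stops and the $r_t$ are nondecreasing. Also $m_{t+1}\le\theta m_t/a_t+m_t+1$, which gives
$$
m_t\le(\Theta+2)/g\quad\text{for all }t\le\ell.
$$

The template $H_r$ consists of $r$ copies of the last piece, called *branches*, with their dangling edges attached to a root. Write $m,k,e,b$ for its numbers of internal vertices, terminals, edges and bases. Put
$$
h=m/b,\qquad\theta_-=\theta-g',\qquad\theta_*=\theta+a_\ell/m_\ell\in[\theta,\theta+g].
$$
Let $\gamma=0$ in the tree case and $\gamma=1$ in the cycle case. Then
$$
e=(1+\theta_*)m=m+k+\gamma b.
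$$
Let $b_t$ be the number of bases in the level-$t$ piece. At most $1/\theta$ levels have $r_t=1$, so
$$
h=m_1+\sum_{t=2}^\ell 1/b_t\le m_1+1/\theta+1. \tag{3}
$$

**Lemma 5.** For $\theta'\in\{\theta_-,\theta_*\}$, the template has a $\theta'$-sharing. The root receives $(\theta_*-\theta')m$.

*Proof.* Start from the $\theta$-sharing constructed above. Keep the shares of the edge $x_0x_1$ in each cycle. The other edges form a tree. On each of them, decrease the upward share by $\theta'-\theta$ times the number of internal vertices below it. All totals are now correct.

Shares inside a base change by at most $gm_1$. They remain nonnegative: on the initial paths of a tree base the downward shares become $\theta',2\theta',\dots$, and all other shares that change have enough room.

The upward share at level $t$ becomes $a_t-(\theta'-\theta)m_t$. It is nonnegative by the stopping rule and the definition of $\theta_*$. Outside the exceptional case, it is at most $3/4+g'm_t\le4/5$.

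In the exceptional case, write $\theta=j+\eta$ with $\eta=\{\theta\}$. As long as $a_t\ge\theta/(j+1)$, we have $r_{t+1}=j+1$, and the identity $1-a_t=\eta m_t$ passes to the next level. Hence
$$
1-a_t\ge\min\{\eta m_t,\,1/(2\Theta+2)\}\ge g'm_t
$$
at every level, and the upward share is at most 1. ∎

### 4.3 Subgraphs and overlaps

Let $J\subseteq H_r$ have $v$ internal vertices, $f$ edges and no isolated terminal. Ignoring dangling edges, call a base *full* if all its edges belong to $J$, and *spanned* if all its nonterminal edges do. Call an internal vertex of $J$ *loose* if it lies in a base that is not full, or if it lies above the bases and has no child edge in $J$.

Let $F$, $S$ and $R$ count full bases, spanned bases and loose vertices. Let $\omega$ count the components of $J$ that contain a spanned base but not the root.

**Lemma 6.** Suppose that $\theta'=\theta_*$, or that $\theta'=\theta_-$ and $J$ avoids the root. Put $\partial=(1+\theta')v-f$. Then
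$$
\partial\ge c\theta R,\qquad v\ge(S-\omega)h.
$$
In the tree case, also $\omega\le5\partial$.

*Proof.* By Lemma 5, $\partial$ is the total share that internal vertices of $J$ hold in edges outside $J$. A loose vertex above the bases contributes at least $\theta'$.

Consider a base that is not full and has $u\ge1$ internal vertices in $J$. In the cycle case, one of them lacks a cycle edge or a terminal edge, and contributes at least $1/(40M)$. In the tree case, a vertex lacking a child edge contributes at least $1/4$. If there is no such vertex, $J$ meets the base in complete proper subtrees. Each of these contributes either at least $1/4$, or $\theta'$ times its number of internal vertices. Since $\theta u=O(1)$, the base always contributes at least $c\theta u$. This proves the first bound.

For the second, assign to each base its own internal vertices and a fraction $1/b_t$ of its ancestor at each level $t\ge2$. By (3), each base is assigned $h$ in total. The component of the root contains everything assigned to its spanned bases. A component whose highest vertex is at level $t$ misses at most
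$$
\sum_{t'>t}b_t/b_{t'}\le\sum_{t'\ge2}1/b_{t'}\le h,
$$
because the $r_t$ are nondecreasing.

Finally, in the tree case, the highest vertex of each component counted by $\omega$ holds at least $1/5$ of its missing parent edge. ∎

An *overlap* is a pair $(J,\sigma)$, where $\sigma$ is an isomorphism from $J$ to a subgraph of $H_r$ that preserves the three kinds of vertices. We fix in advance whether $J$ contains the root.

The subgraph $\sigma(J)$ has the same $\partial$ as $J$. If $R'$ is its number of loose vertices, Lemma 6 gives
$$
R+R'\le C\partial/\theta. \tag{4}
$$

**Lemma 7.** The map $\sigma$ sends each full base onto a base. If $m=O(\log n)$ and $n$ is large, there are at most $(\log n)^{7(F+R)}$ overlaps with given $F$ and $R$.

*Proof.* In the cycle case, cycles map to cycles. In the tree case, two terminals lie in the same base exactly when their distance is at most twice the height of a base. The map $\sigma$ preserves distances within components, and a base is the union of the paths between its terminals. This proves the first claim.

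A full base and the restriction of $\sigma$ to it can be specified in $O(m^2)$ ways. The same bound covers a loose vertex, its image, its edges inside a base and the images of its terminal neighbours.

The rest of $J$ is covered by at most $F+R$ upward paths, starting at loose vertices or at tops of full bases. Two vertices of $H_r$ are joined by at most four paths. So each upward path and its image can be specified in $O(m^4)$ ways. The total is at most $(Cm^6)^{F+R}$. ∎

## 5. Local types

This section supplies the improvement from $\rho^2$ to $T(\rho^2)$. It is used only in the *typed regime*
$$
\rho_0>0,\qquad\delta\le(\log\log n)^{-1/2}.
$$
Here $\lambda\to\infty$, $\lambda=n^{o(1)}$ and $s\to\rho_0$.

Consider the following pair of correlated Galton–Watson trees. The roots have Poisson$(\lambda s)$ common children, each carrying an independent copy of the pair. Each root also has Poisson$(\lambda(1-s))$ private children, carrying independent Poisson$(\lambda)$ trees.

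**Lemma 8.** For every $\eta>0$, there are a depth $d$, a finite set $\Sigma$, and for each $n$ a map from depth-$d$ trees to *types* in $\Sigma$, with the following property. The joint law $\nu_n$ of the two types converges to a symmetric law $\nu$ of full support, and
$$
Z:=\sum_{a,a'}\frac{\nu(a,a')^2}{\nu(a)\nu(a')}\ge\frac{T(\rho_0^2)}{\rho_0^2}-\eta.
$$

*Proof.* The number $Z$ is the sum of the squared eigenvalues of the matrix $\mathsf M=(\nu(a,a')/\sqrt{\nu(a)\nu(a')})$. We prove the following by induction on $d$. For any finite family of rooted trees $t$ of depth at most $d$, we can arrange that $\mathsf M$ has eigenvalues arbitrarily close to the numbers $\rho_0^{|E(t)|}$, with multiplicity. This implies the lemma. For $d=0$, use one type.

Given types of depth $d$, let $N_a$ count the children of the root with type $a$. Form the vector with coordinates $(N_a-\lambda\nu_n(a))/\sqrt{\lambda\nu(a)}$. By the central limit theorem, the vectors of the two trees converge to standard Gaussian vectors with cross-covariance $\rho_0\mathsf M$.

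Let $\mu_i$ be the eigenvalues of $\mathsf M$. Hermite polynomials diagonalize the conditional expectation operator of the Gaussian pair. Its eigenvalues are $\prod_i(\rho_0\mu_i)^{k_i}$ for integers $k_i\ge0$. A rooted tree is a multiset of subtrees, each attached by one edge, so these products approximate the required numbers at depth $d+1$.

The operator is compact. Its compressions to increasingly fine finite partitions into boxes therefore converge to it in norm, and their eigenvalues converge too. Take the new type to be the box containing the vector. Full support follows because the Gaussian pair is nondegenerate. ∎

The type of a vertex in a graph is the type of its tree of nonbacktracking walks. It can be computed in polynomial time, since the centring constants may be rounded to precision $1/n$.

**Lemma 9.** There are types and constants $0<\beta_0<\beta_1\le1$ with
$$
\rho_0^2\beta_1^2/\beta_0\ge T(\rho_0^2)^{1+\varepsilon/2}
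$$
such that the following holds for all large $N$ and $n$. Some test on $N$ pairs of types accepts with probability $P\ge\beta_1^N$ under $\nu_n^{\otimes N}$, and with probability $Q\le\beta_0^N$ when all $2N$ types are independent.

*Proof.* Let $\mathcal L(a,a')=\nu(a,a')/(\nu(a)\nu(a'))$. Let $\mu$ be the mean of $\log\mathcal L$ under the probability law $\mathcal L\nu/Z$. Jensen's inequality gives $\mu\ge\log Z$. Accept if $\sum\log\mathcal L\ge(\mu-\eta)N$.

Markov's inequality for $\prod\mathcal L^2$ gives the bound on $Q$ with $\beta_0=Z\mathrm e^{-2\mu+3\eta}$. Under $\mathcal L\nu/Z$, the sum lies within $\eta N$ of $\mu N$ with probability at least $1/2$. Changing measure gives the bound on $P$ with $\beta_1=Z\mathrm e^{-\mu-2\eta}$. Since $\beta_1^2/\beta_0=Z\mathrm e^{-7\eta}$, a small enough $\eta$ works. ∎

**Lemma 10.** Let $W$ be a set of $O(\log n)$ vertices and $E$ a set of pairs inside $W$. Condition on an event determined by the states of the pairs in $E$. For $w\in W$, let $X_w\in\Sigma^2$ be its types in $A$ and $B$ after deleting the pairs of $E$ that contain $w$. Then, uniformly over events $\mathcal E$,
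$$
\Pr\big((X_w)_{w\in W}\in\mathcal E\big)=(1+o(1))\,\nu_n^{\otimes W}(\mathcal E).
$$

*Proof.* Obtain the conditioned graphs from unconditioned ones by resampling $E$. In the unconditioned union graph, explore the depth-$d$ neighbourhoods of the vertices of $W$ in turn. Abort an exploration as soon as it finds more than $n^{1/10}$ vertices, or a new edge to $W$ or to a previously found vertex. If that edge hits a later vertex of $W$, skip the exploration of that vertex.

A successful exploration determines $X_w$, whatever happens when $E$ is resampled.

Given the past, each offspring law is within total variation $n^{-1/2}$ of its Poisson counterpart. The Galton–Watson pair has expected size $n^{o(1)}$ up to depth $d$. Thus each exploration aborts with conditional probability at most $\xi=n^{-1/20}$. It succeeds with any given value with probability $(1+O(\xi))$ times the $\nu_n$-mass of that value, because all masses are bounded below.

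The outcomes with no abort therefore contribute $(1+o(1))\nu_n^{\otimes W}(\mathcal E)$. An abort leaves at most two values undetermined, and leaving a coordinate unrestricted increases a $\nu_n^{\otimes W}$-probability by at most a constant factor. The other outcomes thus contribute at most $\sum_{j\ge1}(C|W|^2\xi)^j\,\nu_n^{\otimes W}(\mathcal E)$. ∎

## 6. Proof of Theorem 3

By ignoring some seeds, assume $\varepsilon\le\zeta^2/4$. Outside the typed regime, use no test and set $\beta_0=\beta_1=P=Q=1$.

We choose $L$ large, and then $C_*$ large. The constants $c_0,c_1,c_2$ depend on neither. Unnumbered constants may depend on $L$, but not on $C_*$.

### 6.1 Parameters

Since $q/\rho=n^{\delta-1}$, we have $s\sim\rho$ and $s/q\ge n^\zeta$. Put $\vartheta=\log(\lambda\rho)/\log(\lambda/\rho)\ge\zeta$. Then $K_*\le\rho^{-2/\delta}=n^{1-\vartheta}$ and $q\rho=n^{\delta\vartheta-1}$. Hence
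$$
K=o(n),\qquad n^{-1}\le pK\le n^{-\zeta^2/2}. \tag{5}
$$

Define $\theta_0$ by $n(q/s)^{1+\theta_0}=\beta_1/\beta_0$. Then $\theta_0\sim\delta/(1-\delta)$, so
$$
\theta_0\le1/\zeta,\qquad\theta_0\log n\ge\tfrac12\log\lambda,\qquad\theta_0\log K\ge c_0>0. \tag{6}
$$
The threshold $K_*$ enters through the inequality
$$
np\beta_1(pK)^{\theta_0}=\frac{\beta_1^2}{\beta_0}s^{2+2\theta_0}K^{\theta_0}\ge K^{\varepsilon\theta_0/5}. \tag{7}
$$
To check it, consider $-\log(\beta_1^2s^{2+2\theta_0}/\beta_0)$.

- If $\rho_0=0$, it is $(1+o(1))\theta_0\log K_*$.
- In the typed regime, it is at most $(1+\varepsilon/2+o(1))\theta_0\log K_*$, by Lemma 9.
- In the remaining case it is $O(1)$, while $\theta_0\log K\to\infty$.

Since $K\ge K_*^{1+\varepsilon}$, each case gives (7).

Put $c_1=\varepsilon\zeta/100$ and $\Delta=c_1\theta_0\log K/\log n$. Choose $\theta\in[\theta_0+2\Delta,\theta_0+3\Delta]$ with $\{\theta\}\ge\Delta$. Apply Section 4 with $\Theta=2/\zeta$ and $g=\min\{\Delta,\theta/L^3\}$. Then
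$$
\theta_0+\Delta\le\theta_-<\theta_*\le\theta_0+4\Delta.
$$
Let $r$ be the least integer with $g'rm_\ell\ge9/\zeta$. Both $H_r$ and $H_{r+2}$ have $m=O(1/g)=O(\log n)$ internal vertices and $k=O(\theta/g)=O(\log n/\log K)$ terminals. Thus $k\le K$ when $C_*$ is large.

In the typed regime $\theta\to0$, so the bases are trees. We apply the test of Lemma 9 to the $N$ internal vertices of a base that have exactly one child. By (3), $N/h\ge1-1/L-o(1)$.

For an integer $n_0\le n-K-1$, define $G$ by $G^m=n_0^mK^kp^eP^b$. Equivalently,
$$
G=n_0p\,(pK)^{\theta_*}K^{-\gamma/h}P^{1/h}, \tag{8}
$$
which does not depend on the number of branches. At $n_0=n-K-1$, inequality (7) and $1/h\le\theta/L$ give $G\ge K^{\varepsilon\theta_0/10}\ge n^\Delta$.

Now $G\ge1$ forces $n_0\ge1/p\ge n^\zeta$, and $g'\log(s/q)$ is bounded below. So we can decrease $n_0$ to an integer for which
$$
(s/q)^{g'/4}\le G\le(s/q)^{g'/3}. \tag{9}
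$$
Fix this $n_0$. Since $m_1\ge L/\theta$ and $K\ge\sqrt{\log n}$, for large $L$ we have
$$
G^{m_1}\ge\min\{K^{c_2L},n^c\}\ge(\log n)^{10}. \tag{10}
$$

Finally, put $y=\max\{1,n(q/s)^{1+\theta_-}\}$. By (6), the second entry is at most $(\beta_1/\beta_0)\mathrm e^{-\zeta c_0c_1}$. Thus $y=O(1)$, and $y=1$ outside the typed regime. In the typed regime, for large $L$, the bound on $N/h$ gives
$$
y^h\le(\beta_1/\beta_0)^N\le P/Q. \tag{11}
$$

### 6.2 The algorithm

For nonseed vertices $i$ of $A$ and $j$ of $B$, a *witness* is a pair of injective edge-preserving maps $\varphi:H_{r+2}\to A$ and $\psi:H_{r+2}\to B$ satisfying the following conditions.

1. The root maps to $i$ and $j$, and each terminal maps to a matched pair of seeds.
2. Internal vertices map to nonseeds. Under $\varphi$, they map into the first $n_0$ nonseeds other than $i$.
3. In the typed regime, every base passes the test. For a tested vertex $x$, use the type of $\varphi(x)$ in $A$ and the type of $\psi(x)$ in $B$. Each is computed after deleting the images of the two template edges at $x$.

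The algorithm matches every pair that has a witness. It then repeatedly matches an unmatched pair $(i,j)$ if at least $np/3$ matched pairs $(u,u')$ satisfy $iu\in A$ and $ju'\in B$. It tries every value of $n_0$ and lists the permutations it obtains.

Witnesses can be found by colour coding [1]. Colour each graph randomly with $|V(H_{r+2})|$ colours. A given witness has distinct colours in each graph with probability $\mathrm e^{-O(m)}$.

The template has treewidth at most two, so dynamic programming finds such a witness. A state records the images of $O(1)$ vertices, the two sets of colours used, and the counts of type pairs in the current base. These states suffice because a type depends only on the images of a vertex and its two template neighbours. With repetition, the time is $n^{O(1)}\mathrm e^{O(m)}=n^{O(1)}$.

### 6.3 Most true pairs have witnesses

Fix a nonseed $i$. Let $X$ count the maps $\varphi$ for which $(\varphi,\varphi)$ is a witness for $(i,i)$. By Lemma 10,
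$$
\mathbb EX=(1+o(1))(n_0)_m(K)_kp^eP^b.
$$

Two candidate maps $\varphi,\psi$ determine an overlap. The subgraph $J$ is the preimage under $\varphi$ of their shared edges and shared nonseed vertices, and $\sigma=\psi^{-1}\varphi$. Let $k_J$ be the number of terminals of $J$, and use $\theta'=\theta_*$.

Both copies are present with probability $p^{2e-f}$. Given this, all tests pass with probability at most
$$
(1+o(1))P^{2b-F}C^{R+R'}.
$$
Indeed, the $F$ full bases give repeated tests. Lemma 10 describes the types at all tested vertices that are not loose, and leaving a loose vertex unrestricted costs a constant factor. Therefore
$$
\frac{\mathbb EX^2}{(\mathbb EX)^2}\le(1+o(1))\sum_{(J,\sigma)}\frac{C^{R+R'}}{(n_0)_v(K)_{k_J}\,p^fP^F}. \tag{12}
$$

By (8),
$$
n_0^vK^{k_J}p^fP^F=G^v(pK)^{-\partial}\,K^{v-f+k_J+\gamma v/h}\,P^{F-v/h}.
$$
The number $v-f+k_J$ equals the number of components of $J$ avoiding the root, minus the number $\gamma S$ of cycles. By Lemma 6, the exponent of $K$ is therefore nonnegative. In the typed regime, the same lemma gives $P^{F-v/h}\ge P^{5\partial}\ge C^{-\partial/\theta}$.

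We also have $(n_0)_v\ge n_0^v/2$, $(K)_{k_J}\ge(K/\mathrm e)^{k_J}$, $k_J\le C(F+R)$ and $v\ge Fm_1$. By (5) and (6), $(pK)^\partial\le\lambda^{-c\partial/\theta}$. Using (4) and (10), each term of (12) with $v\ge1$ is thus at most
$$
2(\log n)^{-9F}\lambda^{-cR}.
$$
These terms have $F+R\ge1$. By Lemma 7, they sum to $o(1)$ when $C_*$ is large. The term with $v=0$ equals 1.

Hence $X>0$ w.h.p., uniformly in $i$. By Markov's inequality, w.h.p. all but $o(n)$ true pairs have witnesses.

### 6.4 No false pair has a witness

Suppose $i\ne j$ have a witness. Delete two branches, including any branch on which $\varphi$ visits $j$ and any on which $\psi$ visits $i$. This leaves a witness for $H_r$ in which neither root is shared. We bound the expected number of such witnesses. The parameters $m,k,e,b$ now refer to $H_r$, and $\theta'=\theta_-$.

Define the overlap as before. It avoids the root. For a given overlap, there are at most $n_0^mK^kn^{m-v}$ pairs of maps. Their edges are present with probability $p^fq^{2(e-f)}$.

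The two maps agree on terminals, and different terminals use different seeds. So $\sigma$ fixes every terminal of $J$. In the typed regime it therefore fixes each full base pointwise. In every other base, apart from loose vertices, the test uses distinct vertices of $[n]$. By Lemma 10, all tests pass with conditional probability at most $2P^FQ^{b-F}C^{R+R'}$.

Now $q^2/p=q/s$, and
$$
e-f=(1+\theta_-)(m-v)+(\theta_*-\theta_-)m+\partial.
$$
The expected number of witnesses is therefore at most
$$
2G^m(q/s)^{g'm}\sum_{(J,\sigma)}y^{m-v}(Q/P)^{b-F}(q/s)^\partial C^{R+R'}. \tag{13}
$$

Outside the typed regime, $y^{m-v}(Q/P)^{b-F}=1$. In the typed regime, Lemma 6 gives $m-v\le(b-F+5\partial)h$, so (11) bounds this product by $C^{\partial/\theta}$. Also $(q/s)^\partial\le\lambda^{-c\partial/\theta}$.

By (4), each summand in (13) is at most $\lambda^{-cR}$. Since $F\le b$, Lemma 7 and (10) bound the sum by $(\log n)^{8b}\le G^m$. By (9), the expression (13) is at most
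$$
2G^{2m}(q/s)^{g'm}\le2(q/s)^{g'm/3}\le2n^{-3}.
$$
A union bound shows that w.h.p. no false pair has a witness.

### 6.5 Completing the matching

We have $np\ge(\log n)^2$ and $nq^2=o(np)$. Chernoff bounds and union bounds give two properties w.h.p.

- For all $i\ne j$, fewer than $np/3$ vertices $u$ satisfy $iu\in A$ and $ju\in B$.
- Every nonempty set $U$ with $|U|\le n/4$ has at least $|U|np/3$ edges of $A\cap B$ to its complement.

By the first property, the last stage makes no false match. By the second, applied to the unmatched set, it continues until every vertex is matched. ∎

## 7. Proof of Theorem 1

Assume $\varepsilon<1$, and put $\zeta=\varepsilon^2/10$.

**Case 1: $\delta>1-\zeta$.** Here $\rho<qn^\zeta\le n^{-\varepsilon/2}$, so $K_*\ge\alpha\rho^{-2}\ge\alpha n^\varepsilon$. Put $K=\lceil Cn^\zeta\rho^{-2}\log n\rceil$. If $K\ge n$, list all permutations. Otherwise guess the images of $K$ fixed vertices.

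For the correct guess and nonseeds $i,j$, consider the sum of $(A_{iu}-q)(B_{ju}-q)$ over seeds $u$. Its mean is $K\rho q(1-q)$ if $i=j$, and 0 otherwise. Its terms are independent, are bounded by 1, and have variance $O(q(q+\rho))$. By Bernstein's inequality, thresholding identifies all true pairs w.h.p. The time is $n^{K+O(1)}\le\exp(K_*^{1+\varepsilon})$.

**Case 2: $\delta\le1-\zeta$ and $\log(\lambda\rho)<\zeta\log(\lambda/\rho)$.** Here $\rho\to0$ and $K_*\ge n^{1-\zeta-o(1)}$. Listing all permutations is within the time bound.

**Case 3: all other parameters.** Apply Theorem 3 with $\varepsilon/4$ in place of $\varepsilon$, and let $K$ be its number of seeds.

If $K_*\ge(\log n)^{2/\varepsilon}$, guess the seeds. This takes time $n^{K+O(1)}\le n^{O(1)}\exp(K_*^{1+\varepsilon})$.

Otherwise $K$ is polylogarithmic, and Proposition 4 applies when $C$ is large. Since $K\ge K_*\ge\alpha/\rho^2$, we have $\log(1/s)=O(\log K)$. The time is therefore $n^{O(1)}\exp(O(K\log K))$. This is within the bound, because
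$$
K\log K=O\big(\log n+K_*^{1+\varepsilon/2}\big).
$$

For detection, accept if the output permutation has at least $\binom n2(q^2+\rho q/4)$ common edges. The permutation $\pi$ meets this threshold w.h.p. Under $\mathbb Q$, each permutation meets it with probability at most $\exp(-cn^2\rho\min\{q,\rho\})=o(1/n!)$. ∎
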